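\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Gap}{\mathrm{Gap}(f)}
\newcommand{\cX}{\mathcal X}
\newcommand{\Gibbs}{\mathrm{Gibbs}^u(\cX)}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\hM}{\widehat M}
\newcommand{\hU}{\widehat{\mathcal U}}
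\newcommand{\hf}{\hat f}
\newcommand{\hg}{\hat g}
\newcommand{\hx}{\hat x}
\newcommand{\hmu}{\hat\mu}
\newcommand{\hnu}{\hat\nu}
\newcommand{\zin}{z_{\mathrm{in}}}
\newcommand{\zout}{z_{\mathrm{out}}}

\begin{document}

\title{Expanding on Average Diffeomorphisms without Exponent Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Carrasco, Obata, Saghin and Yang proved that an expanding on average partially hyperbolic diffeomorphism with two-dimensional center and small enough center Jacobian has finitely many ergodic SRB measures, which describe almost every orbit. We remove the assumption on the Jacobian. In class $C^\infty$, expansion on average alone implies that the empirical measures of almost every point accumulate only on SRB measures. Unless an ergodic SRB measure has a zero exponent, there are finitely many of them and their basins cover a set of full volume. In class $C^r$ the same holds if no holonomy invariant center direction expands more than $r$ times more slowly than the other one. The factor $r$ is optimal: for every finite $r>1$ there is a $C^r$ expanding on average diffeomorphism with no SRB measure at all. Existence, finiteness and basin covering extend to center bundles of any dimension.
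\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}

Let $f$ be a diffeomorphism of a closed Riemannian manifold $M$. The statistics of the orbit of a point $x$ are recorded by its empirical measures
\[
\delta_x^{(n)}=\frac1n\sum_{i=0}^{n-1}\delta_{f^i(x)}.
\]
The points for which they converge to $\mu$ form the \emph{basin} $\cB(\mu)$, and $\mu$ is \emph{physical} when its basin has positive volume. By an \emph{SRB measure} we mean an invariant probability whose entropy equals the integrated sum of its positive Lyapunov exponents. Zero exponents are allowed. Ergodic hyperbolic SRB measures are physical, and following Palis \cite{Palis} one would like to know when finitely many of them describe almost every orbit.

For a partially hyperbolic splitting $TM=E^s\oplus E^c\oplus E^u$, the classical results concern center exponents of a single sign \cite{ABV,BV}. Carrasco, Obata, Saghin and Yang \cite{COSY} recently treated a two-dimensional center with exponents of both signs and no domination. Their setting is that of $C^2$, $u$-center bunched diffeomorphisms, for which $E^c$ has linear holonomies $h^u_{q,p}$ along unstable leaves. We will only need these holonomies to exist. The terminology is recalled in Section~\ref{sec:prelim}.

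\begin{definition}[\cite{COSY}]\label{def:EA}
Suppose that $E^c$ has dimension two and has unstable holonomies. Then $f$ is \emph{expanding on average} if there is $C>0$ such that
\[
\liminf_{n\to\infty}\frac1{n\Leb^u(D)}\int_D\log\big\|D_qf^n|_{h^u_{q,p}\ell}\big\|\,d\Leb^u(q)\ge C
\]
for every unstable disk $D$, with center $p$, and every line $\ell\subset E^c_p$.
\end{definition}

Let $C_{EA}$ be the best constant. The main theorem of \cite{COSY} gives finitely many ergodic hyperbolic SRB measures whose basins cover almost every point, provided that
\[
\Gap=C_{EA}-\sup_{p\in M}\limsup_{n\to\infty}\frac1n\log\big|\det D_pf^n|_{E^c}\big|
\]
is positive. This is a condition on all orbits, and a single periodic point can destroy it. We determine what happens without it.

Recall that a \emph{$u$-Gibbs measure} is an invariant probability with absolutely continuous conditional measures on unstable leaves. Write $\lambda^{-c}\le\lambda^{+c}$ for the center exponents and $E^{-c},E^{+c}$ for their Oseledets directions. For $1<r\le\infty$ consider the condition
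\begin{equation}\tag{$\ast_r$}\label{eq:star}
\text{no ergodic $u$-Gibbs measure with $\lambda^{+c}>r\lambda^{-c}>0$ has $h^u$-invariant $E^{-c}$.}
\end{equation}
It is empty when $r=\infty$.

\begin{maintheorem}\label{thm:A}
Let $f$ be a $C^r$ expanding on average diffeomorphism, $1<r\le\infty$, satisfying \eqref{eq:star}.
\begin{enumerate}
\item For almost every $x\in M$, either $x$ is in the basin of an ergodic hyperbolic SRB measure, or every accumulation point of $\delta_x^{(n)}$ is an SRB measure with $\lambda^{-c}=0$ almost everywhere. In particular, $f$ has an SRB measure.
\item If no ergodic SRB measure has a zero exponent, then $f$ has finitely many ergodic SRB measures $\mu_1,\dots,\mu_p$, and
\[
\vol\Big(\bigcup_{i=1}^p\cB(\mu_i)\Big)=1.
\]
\end{enumerate}
\end{maintheorem}

If $\Gap>0$, every ergodic $u$-Gibbs measure has $\lambda^{-c}<0$ \cite[Section 3]{COSY}. This sign condition implies both \eqref{eq:star} and the hypothesis of item~2. So it is all that is needed, even in class $C^{1+\alpha}$. Theorem~\ref{thm:A} also allows the sign of $\lambda^{-c}$ to change from one $u$-Gibbs measure to another.

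\subsection{Higher dimensional centers and further properties}

Now let $E^c$ have any dimension. The \emph{index} of an ergodic measure is the number of its positive exponents. Suppose that $TM=F^-\oplus F^0\oplus F^+$ is a dominated splitting with $E^u\subset F^+$, where $F^0$ is trivial or has unstable holonomies. The main case is $F^0=E^c$. The set $\cX$ of $k$-planes $P$ with $F^+\subset P\subset F^0\oplus F^+$, if nonempty, is called an \emph{admissible bundle of $k$-planes}.

The holonomies lift unstable leaves to $\cX$, so it makes sense to speak of $u$-Gibbs measures on $\cX$. For an ergodic measure $\hmu$ on $\cX$, let $a(\hmu)$ be the smallest exponent along $P$, and $b(\hmu)$ the largest exponent on $TM/P$.

\begin{definition}\label{def:rEA}
The diffeomorphism $f$ is \emph{$r$-expanding on average} if, whenever $k$ is the index of an ergodic $u$-Gibbs measure, there is an admissible bundle $\cX$ of $k$-planes such that
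\[
a(\hmu)>0\qquad\text{and}\qquad b(\hmu)\le r\,a(\hmu)
\]
for every ergodic $u$-Gibbs measure $\hmu$ on $\cX$ whose projection to $M$ has index at least $k$. Here and below, the inequality $b\le ra$ is void if $r=\infty$.
\end{definition}

The diffeomorphisms of Theorem~\ref{thm:A} have this property (Lemma~\ref{lem:EA}). It also holds when the $u$-Gibbs measures on $\cX$ always carry the $k$ largest exponents, which is the analogue of the irreducibility condition of Furstenberg--Kifer \cite{FK}. If all ergodic $u$-Gibbs measures have the same index, the second inequality follows from the first.

\begin{maintheorem}\label{thm:B}
Let $f$ be a $C^r$ partially hyperbolic diffeomorphism, $1<r\le\infty$, which is $r$-expanding on average.
\begin{enumerate}
\item For almost every $x\in M$, either $x$ is in the basin of an ergodic hyperbolic SRB measure, or non-hyperbolic SRB measures have positive weight in the ergodic decomposition of every accumulation point of $\delta_x^{(n)}$.
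\item If no ergodic SRB measure has a zero exponent, then there are finitely many of them, and their basins cover a set of full volume.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
In item~2 of Theorem~\ref{thm:B}, assume moreover that all ergodic $u$-Gibbs measures have the same index. Then each ergodic SRB measure is the average of finitely many measures, cyclically permuted by $f$, which have exponential decay of correlations for H\"older observables under the corresponding power of $f$. H\"older observables also satisfy large deviation estimates and the almost sure invariance principle.
\end{maintheorem}

We do not know whether the assumption on the index is needed in Theorem~\ref{thm:C}.

\subsection{Examples and sharpness}

Section~\ref{sec:examples} contains a simple example with $\Gap<0$ and no domination in the center, to which all three theorems apply. It also contains an analytic expanding on average diffeomorphism with $\Gap=0$ and no physical measure, so the hypothesis in item~2 cannot be dropped. Our last result shows that \eqref{eq:star} cannot be dropped either, and that its constant is optimal for every finite $r$.

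\begin{maintheorem}\label{thm:D}
For any $1<r<r'<\infty$ there is a $C^r$ partially hyperbolic, $u$-center bunched diffeomorphism of $\T^6$ which is expanding on average, satisfies $(\ast_{r'})$, and has no SRB measure.
\end{maintheorem}

\subsection{Context and relation with other works}

Alternatives like the one in Theorem~\ref{thm:B} were obtained for one-dimensional centers by Crovisier--Yang--Zhang \cite{CYZ}, see also \cite{HYY}, and for dominated sums of lines by Burguet \cite{BurguetCenter}. Cao and Mi \cite{CaoMi} proved finiteness and basin covering when $E^c$ is a dominated sum of bundles along each of which every ergodic $u$-Gibbs measure has exponents of one strict sign. Those works also treat attractors. On a closed manifold, their settings fall under the case $F^0=\{0\}$ of Definition~\ref{def:rEA}. As in \cite{CaoMi}, we look at the ergodic components of least index.

Without domination, SRB measures have been constructed from effective hyperbolicity \cite{CDP}, which is the route taken in \cite{COSY}, or from Yomdin theory \cite{Yomdin}. The second route is due to Burguet for surfaces \cite{BurguetSurface} and to Ben Ovadia--Burguet in higher dimension \cite{BB}. The latter prove basin covering for points with nonzero exponents in a strong sense, and leave finiteness open. In class $C^r$ they need $k$-planes to expand faster than $3k^2R(f)/(r-1)$, where $R(f)$ is the global dilation of $f$. Nonzero exponents in a weaker sense do not suffice, even under partial hyperbolicity \cite{Non}.

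From \cite{BB,BurguetSurface,Yomdin} we take the idea of approximating disks by polynomials and counting the pieces of their iterates along a tree. We replace the algebraic lemma by the Remez inequality, and follow the non-smooth part of a disk separately. This gives the threshold $b\le ra$, which involves only the measure under study. Lifting $u$-Gibbs measures by holonomy, using large deviations for the lifts, and deducing mixing from strong positive recurrence \cite{BCS} are ideas of \cite{COSY}. Small oscillations near a saddle are a known source of $C^r$ counterexamples \cite{BurguetPhysical,Buzzi}. The task in Theorem~\ref{thm:D} is to make them compatible with expansion on average.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:gibbs} shows that typical planes equidistribute towards lifted $u$-Gibbs measures, with exponential estimates. Section~\ref{sec:disks} contains the main argument, which is valid for any $C^r$ diffeomorphism. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:finite}, Theorem~\ref{thm:C} in Section~\ref{sec:mixing}, and Theorem~\ref{thm:D} in Section~\ref{sec:examples}.

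\section{Preliminaries}\label{sec:prelim}

\subsection{Partial hyperbolicity and holonomies}

For finite $r>1$ we write $\|\cdot\|_r$ for the $C^r$ norm, in the H\"older sense if $r$ is not an integer. A diffeomorphism is \emph{partially hyperbolic} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ into nontrivial bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. Unstable leaves $W^u(p)$ are those tangent to $E^u$. We write $m(\cdot)$ for the conorm.

A continuous invariant bundle $F$ \emph{has unstable holonomies} if there are linear isomorphisms $h^u_{q,p}:F_p\to F_q$, for $q\in W^u(p)$, which are continuous on pairs at bounded leaf distance and satisfy
\[
h^u_{z,q}\circ h^u_{q,p}=h^u_{z,p},\qquad D_qf\circ h^u_{q,p}=h^u_{f(q),f(p)}\circ D_pf.
\]
By a theorem of Saghin \cite{Saghin}, $E^c$ has unstable holonomies if $f$ is $C^2$ and \emph{$u$-center bunched}, that is, if $\|Df|_{E^c}\|<m(Df|_{E^c})\,m(Df|_{E^u})$ at every point.

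\subsection{Exponents of planes}

Fix $0<k<\dim M$. Let $\hM$ be the bundle of $k$-planes in $TM$, with normalized volume $\hvol$ and induced map $\hf$. Hats denote objects on $\hM$. For $\hx=(x,P)$ put
\begin{gather*}
a_n(\hx)=\log m(D_xf^n|_P),\qquad J_n(\hx)=\big|\det D_xf^n|_P\big|,\\
b_n(\hx)=\log\big\|D_xf^n:T_xM/P\to T_{f^n(x)}M/D_xf^n(P)\big\|.
\end{gather*}
Let $\hmu$ be an invariant probability. The Oseledets theorem, applied to $P$ and $TM/P$, gives invariant functions $a$ and $b$ such that almost everywhere
\begin{equation}\label{eq:osel}
\max_{0\le i<n}\Big(|a_n(\hf^i\hx)-na(\hx)|+|b_n(\hf^i\hx)-nb(\hx)|\Big)=o(n).
\end{equation}
The exponents on $P$ and on $TM/P$ together are the exponents of $f$. Let $E^+$ and $E^-$ be the sums of the Oseledets spaces with positive and with negative exponents. Over a point of index $k$, the conditions $a>0$, $b\le0<a$ and $P=E^+$ are equivalent.

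If all ergodic components of $\mu$ have index $k$, we write $\hmu^+$ for its lift to $E^+$. It is the only invariant lift that maximizes $\int\log J_1$. Likewise, if $\mu$ is also hyperbolic, its lift $\hmu^-$ to $E^-$ is the only minimizer among lifts to planes of the complementary dimension.

\subsection{SRB measures}

By Ruelle's inequality, a measure is SRB if and only if almost all its ergodic components are. SRB measures have conditional measures on Pesin unstable manifolds that are equivalent to volume \cite{Brown,LY}. In particular they are $u$-Gibbs.

On a Pesin block, local stable manifolds have uniform size and vary continuously. Their holonomies between nearby transversals with bounded $C^{1+\alpha}$ geometry have bounded Jacobians \cite[Chapter 8]{BP}. Hence ergodic hyperbolic SRB measures are physical, and there are at most countably many of them.

\section{Grassmannian \texorpdfstring{$u$}{u}-Gibbs measures}\label{sec:gibbs}

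\subsection{Lifted unstable leaves}

Let $\cX\subset\hM$ be an admissible bundle. The lifted leaf through $F^+_p\oplus P^0$, where $P^0\subset F^0_p$, is
\[
\{F^+_q\oplus h^u_{q,p}P^0:\ q\in W^u(p)\}.
\]
These leaves form a continuous invariant lamination of $\cX$. We give them the metric and the volume of $W^u(p)$, so $\hf$ expands them with bounded distortion. Let $\Gibbs$ be the set of invariant probabilities on $\cX$ with absolutely continuous conditional measures on these leaves.

\begin{lemma}\label{lem:PS}
\begin{enumerate}
\item $\Gibbs$ is compact and convex, and contains almost every ergodic component of each of its elements. The conditional measures on plaques have the usual positive Pesin--Sinai densities.
\item Let $E_i$ be subsets of lifted disks of a fixed radius, with volumes bounded away from zero, and let $n_i\to\infty$. Then the averages of $\delta^{(n_i)}_{\hx}$ over $\hx\in E_i$ accumulate only on $\Gibbs$.
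\end{enumerate}
\end{lemma}

These are the results of Pesin--Sinai \cite{PS}, see \cite[Section 11.2]{BDV}. Their proofs use only the continuity of the lamination, expansion and bounded distortion. They are carried out for lifts to lines in \cite[Section 4.1]{COSY}. The sets in item~2 may vary with $i$: up to a boundary term of vanishing mass, the averages have uniformly bounded densities on the plaques of any lamination box, and this bound passes to the limit.

\begin{lemma}\label{lem:EA}
Suppose that $E^c$ has dimension two and has unstable holonomies. Let $\cX$ be the bundle of planes $E^u\oplus\ell$, where $\ell\subset E^c$ is a line. Then $f$ is expanding on average if and only if $a(\hmu)>0$ for every ergodic $\hmu\in\Gibbs$. In that case:
\begin{enumerate}
\item every ergodic $u$-Gibbs measure has $\lambda^{+c}>0$;
\item \eqref{eq:star} holds if and only if $b(\hmu)\le ra(\hmu)$ for every ergodic $\hmu\in\Gibbs$, and then $f$ is $r$-expanding on average.
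\end{enumerate}
\end{lemma}

\begin{proof}
By domination, $a(\hmu)=\int\log\|Df|_\ell\|\,d\hmu$, and $b(\hmu)$ is the other center exponent. If $f$ is expanding on average, apply the definition to a lifted disk in which almost every point is generic for $\hmu$. This gives $a(\hmu)\ge C$. The converse follows from Lemma~\ref{lem:PS}, because the integral has a positive minimum on $\Gibbs$. For item~1, apply the definition to a disk in which almost every point is Lyapunov regular for the given measure.

If $b(\hmu)>a(\hmu)$, then $\hmu$ is the lift of its projection to $E^{-c}$. That lift is in $\Gibbs$ exactly when $E^{-c}$ is $h^u$-invariant, which proves the equivalence in item~2. Finally, the possible indices are $\dim E^u+1$ and $\dim E^u+2$. In Definition~\ref{def:rEA}, use $\cX$ for the first and the bundle $\{E^c\oplus E^u\}$ for the second.
\end{proof}

\subsection{Large deviations}

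Say that a $k$-plane is \emph{in general position} if it is transverse to $F^-\oplus F^0$ and meets $F^-$ trivially. These planes form an open set, of full measure in every fiber of $\hM$. The next result extends estimates of \cite{Dolgopyat} and \cite[Section 4.5]{COSY}.

\begin{proposition}\label{prop:LD}
Let $\mathcal V$ be a neighborhood of $\Gibbs$ among probabilities on $\hM$. There is $c>0$ such that, for every compact set $\Omega$ of planes in general position,
\[
\hvol\{\hx\in\Omega:\ \delta^{(n)}_{\hx}\notin\mathcal V\}\le C_\Omega\, e^{-cn}.
\]
\end{proposition}

\begin{proof}
By the Hahn--Banach theorem and compactness, it suffices to bound the volume of $\{S_n\varphi\ge0\}$. Here $S_n$ denotes Birkhoff sums, and $\varphi$ is continuous, with $|\varphi|\le1$ and $\int\varphi\,d\hmu<-4\gamma<0$ on $\Gibbs$.

We first work in a lifted unit disk. Let $\delta_N$ be the supremum of the volumes of $\{S_N\varphi\ge-4\gamma N\}$ in lifted disks of radius two. Lemma~\ref{lem:PS} gives $\delta_N\to0$. Define the children of a unit disk $D$ as the unit disks centered at a maximal $1$-separated subset of $\hf^N(D)$. For large $N$, their preimages have bounded overlap and lie in the double of $D$. On each preimage $S_N\varphi$ oscillates by less than $\gamma N$.

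Call a child bad if $S_N\varphi\ge-3\gamma N$ somewhere on its preimage. The preimages of the bad children have total volume at most $C\delta_N$, with $C$ independent of $N$. Consider the descendants of generation $j$ whose lineage is bad at $i$ prescribed generations. By bounded distortion, their preimages in $D$ have total volume at most $C^j\delta_N^i$. If $n$ is large and $S_n\varphi\ge-\gamma n$, then at least $\gamma j/2$ of the first $j=\lfloor n/N\rfloor$ generations are bad. Hence
\[
\Leb^u\big(D\cap\{S_n\varphi\ge-\gamma n\}\big)\le\big(2C\delta_N^{\gamma/2}\big)^j,
\]
which decays exponentially once $N$ is large. The unstable foliation is absolutely continuous with bounded Jacobians, and local holonomies $h^u$ are bounded. So the same decay holds for the natural volume of $\cX$.

For $P$ in general position, let $P^0$ be the projection of $P\cap(F^-\oplus F^0)$ to $F^0$, and put $\operatorname{pr}(P)=F^+\oplus P^0\in\cX$. By domination, the orbits of $P$ and $\operatorname{pr}(P)$ are forward asymptotic, uniformly on $\Omega$. For large $n$, therefore, $S_n\varphi(P)\ge0$ implies $S_n\varphi(\operatorname{pr}P)\ge-\gamma n$. On each fiber $\operatorname{pr}$ is a submersion, and it depends continuously on the base point. So it sends $\hvol|_\Omega$ to a measure with bounded density.
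\end{proof}

\section{Iteration of disks}\label{sec:disks}

This section is devoted to the following result. Partial hyperbolicity plays no role in it.

\begin{theorem}\label{thm:local}
Let $f$ be a $C^r$ diffeomorphism, $1<r\le\infty$. Let $\hmu$ be an invariant probability on $\hM$ with $a\ge0$ and $b\le ra$ almost everywhere. Write $\mu_x$ for the ergodic components of its projection.
\begin{enumerate}
\item Suppose that, on a set of positive measure, $b\le0<a$ and $\mu_x$ is not SRB. Then $\hmu$ has a neighborhood $\hU$ such that $\hvol\{\hx:\delta^{(n)}_{\hx}\in\hU\}$ decays exponentially.
\item Suppose that $\hmu$ is bounded below by a positive multiple of $\hnu^+$, where $\nu$ is an ergodic hyperbolic SRB measure of index $k$. Then $\hmu$ has a neighborhood $\hU$ such that $x\in\cB(\nu)$ for almost every $\hx$ with $\delta^{(n)}_{\hx}\in\hU$ infinitely often.
\end{enumerate}
\end{theorem}

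\subsection{Standard disks}

In this subsection and the next, $r$ is finite. Fix $R\ge1$ with $\|Df^{\pm1}\|<e^R$, a number $\epsilon\in(0,1)$, and an integer $q\ge r+5R/\epsilon$. For a large integer $L$ put
\[
g=f^L,\quad H=e^{RL},\quad\eta=e^{-\epsilon L},\quad\kappa=H^{-5},\quad
\xi=a_L-\frac{(b_L-a_L)^+}{r-1}.
\]
Put also
\[
R'=\Big(4k+10+\frac2{\min\{r,2\}-1}\Big)R.
\]
The constants $C$ and $c$, and those implicit in $\asymp$, may depend on $f$, $r$ and $\epsilon$ but not on $L$. The number $\rho_0>0$ is small in terms of $L$. We work in a fixed finite atlas.

A \emph{standard disk of scale $\rho\le\rho_0$} is a set which, in a chart and up to a Euclidean isometry, has the form
\[
\Gamma=\{\rho\,(t,\phi(t)+\psi(t)):\ t\in\R^k,\ |t|\le2\},\qquad\|\phi\|_q\le1,\quad\|\psi\|_r\le\kappa.
\]
We call $t$ the parameter. The \emph{center} is $t=0$ and the \emph{core} is $|t|\le1$. For $x\in\Gamma$ we write $\hx=(x,T_x\Gamma)$.

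\begin{lemma}\label{lem:step}
Every standard disk $\Gamma$, of scale $\rho$, has an exceptional subset $\mathcal E$ with the following property. Let $x$ be in the core, and let $\rho'\le\rho_0$ satisfy
\[
\rho'\le\rho\, e^{\xi(\hx)-4\epsilon L}\ \text{ if }x\notin\mathcal E,\qquad\rho'=\rho\, e^{-R'L}\ \text{ if }x\in\mathcal E.
\]
Then $g(\Gamma)$ contains a standard disk $\Gamma'_x$ of scale $\rho'$, centered at $g(x)$, and:
\begin{enumerate}
\item $g^{-1}:\Gamma'_x\to\Gamma$ is $\frac12$-Lipschitz in the parameters;
\item $J_L\asymp J_L(\hx)$ on $g^{-1}(\Gamma'_x)$;
\item the union of the sets $g^{-1}(\Gamma'_x)$ with $x\in\mathcal E$ has volume at most $e^{-cL}\rho^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: polynomial approximation.} Rescale source and target by $\rho$. As $\rho_0\to0$, the map $g$ becomes $C^r$-close to an affine map, whose linear part $A$ satisfies $\|A^{\pm1}\|\le H$. So, up to a translation, $g(\Gamma)$ is parametrized by $A\sigma$, where
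\[
\sigma(t)=(t,\phi(t))+\Psi(t),\qquad\|\Psi\|_r\le2\kappa.
\]
Let $s_0=e^{-1}\eta H^{-2/(r-1)}$. For each of the $O(L)$ numbers $s\in e^{\mathbb Z}\cap[s_0,\eta]$, cover the unit ball by a grid of cubes of side $s$. On the cube with center $t_*$, take the Taylor polynomials of degree $q-1$ of $(t,\phi)$ and of degree $\lceil r\rceil-1$ of $\Psi$. This gives, on the cube of side two,
\begin{equation}\label{eq:taylor}
s^{-1}\sigma(t_*+st)=Q(t)+E(t),\qquad\|E\|_r\le C(s^{q-1}+\kappa s^{r-1})\le C\kappa s^{r-1},
\end{equation}
where $Q$ is a polynomial of degree less than $q$. Consider the vector valued polynomials
\[
p_1(t)=\wedge^k(A\,DQ(t)),\qquad p_2(t)=\wedge^{k-1}(A\,DQ(t)),\qquad p_3(t):v\mapsto p_1(t)\wedge Av.
\]
Their degrees are at most $kq$. The matrix $A\,DQ$ is within $CH\kappa$ of the derivative of $g$ along $\Gamma$, whose singular values are at least $H^{-1}$. Since $H^4\kappa$ is small, at the corresponding point of $\Gamma$ we have
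\begin{equation}\label{eq:pi}
\|p_1\|\asymp J_L,\qquad\|p_2\|\asymp e^{-a_L}J_L,\qquad\|p_3\|\asymp e^{b_L}J_L.
\end{equation}

\emph{Step 2: the exceptional set.} A point is exceptional if, for some $s$, some cube containing it and some $i$, the value $\|p_i\|$ at the point is less than $\eta$ times its supremum on the cube. We use the Remez inequality of Brudnyi--Ganzburg \cite{BG}: a nonzero polynomial $p$ of degree at most $d$ on a convex body $V\subset\R^k$ satisfies
\[
\Leb\{t\in V:\ \|p(t)\|\le\theta\sup\nolimits_V\|p\|\}\le4k\,\theta^{1/d}\Leb(V).
\]
By equivalence of norms, $\|Dp_i\|\le C\sup\|p_i\|$ on any fixed complex ball. So $\|p_i\|\le C\eta\sup\|p_i\|$ within distance $\eta$ of the points declared exceptional by $p_i$. Now sum over $i$, the cubes and $s$. In the original parameter, the $\eta s_0$-neighborhood of $\mathcal E$ has measure at most $CL\eta^{1/kq}$. For $x\in\mathcal E$, the set $g^{-1}(\Gamma'_x)$ will have diameter at most $CHe^{-R'L}\le\eta s_0$ in this parameter. This gives item~3.

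\emph{Step 3: the smooth part of the new disk.} Let $x\notin\mathcal E$. From now on $a_L$ and $b_L$ denote the values at $\hx$. Take the largest $s$ in our list with
\begin{equation}\label{eq:s}
s\le\eta\, e^{-(b_L-a_L)^+/(r-1)},
\end{equation}
and let $t_0$ represent $x$ in a cube of that size. Write $\rho'=\rho s\lambda$. The hypothesis on $\rho'$ gives $\lambda\le\eta^2e^{a_L}$.

Split the target orthogonally into the image of $A\,DQ(t_0)$ and its complement. Write accordingly $A=(A_1,A_2)$ and $AQ-AQ(t_0)=(Q_1,Q_2)$. For complex $t$ with $|t-t_0|\le c\eta$ we have
\[
\|p_i(t)-p_i(t_0)\|\le\tfrac12\|p_i(t_0)\|,\qquad i=1,2,3.
\]
The coordinate of $p_1(t)$ along $p_1(t_0)$ is $\pm\det DQ_1(t)$, so $|\det DQ_1(t)|\ge\frac12\|p_1(t_0)\|$. Put
\[
\Pi=A_2-DQ_2\,DQ_1^{-1}A_1.
\]
By Cramer's rule, after multiplication by $\det DQ_1$ the entries of $DQ_2\,DQ_1^{-1}$, $DQ_1^{-1}$ and $\Pi$ are, up to sign, coordinates of $p_1$, $p_2$ and $p_3$ respectively. By \eqref{eq:pi}, on the complex ball
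\[
\|DQ_2\,DQ_1^{-1}\|\le C,\qquad\|DQ_1^{-1}\|\le Ce^{-a_L},\qquad\|\Pi\|\le Ce^{b_L}.
\]
Lifting radial segments, we obtain a holomorphic inverse branch of $Q_1$ on a ball of radius $\eta e^{a_L}/C$, which sends $0$ to $t_0$ and real points to real points. Define
\[
t(u)=Q_1^{-1}(\lambda u),\qquad\phi'(u)=\lambda^{-1}Q_2(t(u)),\qquad|u|\le(C\eta)^{-1}.
\]
Then $\phi'(0)=0$, $D\phi'(0)=0$ and $\|D\phi'\|\le C$. On $|u|\le4$, the Cauchy estimates give
\begin{equation}\label{eq:cauchy}
\|\phi'\|_{q+2}\le C\eta\le1,\qquad\|t-t_0\|_q\le C\lambda e^{-a_L},\qquad\|\Pi\circ t\|_q\le Ce^{b_L}.
\end{equation}

\emph{Step 4: the non-smooth part.} Let $F(u)=\lambda^{-1}\big(E(t(u))-E(t_0)\big)$ for real $u$. By \eqref{eq:taylor} and \eqref{eq:cauchy},
\[
\|F\|_r\le C\kappa s^{r-1}e^{-a_L},\qquad\|AF\|_r\le CH^2\kappa.
\]
At scale $\rho'$ around $g(x)$, a piece of $g(\Gamma)$ is parametrized by $(u+A_1F(u),\ \phi'(u)+A_2F(u))$. The first component is $C^r$-close to the identity. So this piece contains the graph of a function $\phi'+\psi'$ over the ball of radius two, where
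\begin{align*}
\psi'(u+A_1F(u))&=\phi'(u)-\phi'(u+A_1F(u))+A_2F(u)\\
&=\Pi(t(u))F(u)+O_{C^r}\big(\|AF\|_r^2\big).
\end{align*}
Using \eqref{eq:s}, we get
\[
\|\psi'\|_r\le C\kappa s^{r-1}e^{b_L-a_L}+CH^4\kappa^2\le C\kappa\,(\eta^{r-1}+H^{-1})\le\kappa.
\]
The graph is therefore a standard disk. Item~1 follows from \eqref{eq:cauchy}, and item~2 from \eqref{eq:pi} and the estimate on $p_1$.

Finally, let $x\in\mathcal E$. By \eqref{eq:pi}, $\|p_i\|\ge\eta_0\sup\|p_i\|$ at every point, with $\eta_0=H^{-2k-3}$. Repeat Steps~3 and~4 with the same $s$, using the complex ball of radius $c\eta_0$. They apply whenever $\lambda\le\eta_0^2e^{a_L}$, and this holds for $\rho'=\rho e^{-R'L}$.
\end{proof}

\subsection{The tree of standard disks}

The \emph{type} $\tau$ of a point in the core of $\Gamma$ records the integers $\lfloor\log J_L\rfloor$ and $\lfloor\xi\rfloor$, and whether the point is exceptional. There are at most $CL^2$ types. Put $J_\tau=e^{\lfloor\log J_L\rfloor}$. Let $\rho'=\rho e^{-R'L}$ for exceptional types, and
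\[
\rho'=\min\{\rho_0,\ \rho\, e^{\lfloor\xi\rfloor-4\epsilon L}\}
\]
for the others. In all cases $\rho'\ge\rho e^{-R'L}$.

Fix $c_0>0$ such that the core of any standard disk of scale $\rho'$ contains the intrinsic ball of radius $3c_0\rho'$ about its center. Among the images of the points of type $\tau$, choose a maximal $c_0\rho'$-separated set for the intrinsic distance of $g(\Gamma)$. The disks of Lemma~\ref{lem:step} centered at these points are the \emph{children of type $\tau$}. Assign each point $x$ of type $\tau$ to a child whose center is within $c_0\rho'$ of $g(x)$.

\begin{lemma}\label{lem:valence}
\begin{enumerate}
\item There are at most $CJ_\tau(\rho/\rho')^k$ children of type $\tau$. If $\tau$ is exceptional, the bound improves by the factor $e^{-cL}$.
\item If $\rho'=\rho_0$, the points of type $\tau$ in any ball of radius $\rho_0H^{-2}$ are assigned to at most $C$ children.
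\end{enumerate}
\end{lemma}

\begin{proof}
The intrinsic balls of radius $c_0\rho'/2$ about the centers are disjoint. Their preimages lie in $\Gamma$ and have volume at least $(\rho')^k/(CJ_\tau)$. Together with Lemma~\ref{lem:step}(3), this gives item~1. In item~2, since $\Gamma$ is a Lipschitz graph, the images of the points form a set of intrinsic diameter at most $C\rho_0/H$. So the relevant centers all lie in the core of one child, where they are $c_0\rho_0$-separated.
\end{proof}

Start from a disk $\Gamma_0$ of scale $\rho_0$ that is flat in a chart, and iterate. Each $x$ in its core determines disks $\Gamma_i\ni g^i(x)$, with scales $\rho_i$, and types $\tau_i$. We call the passage from $\Gamma_i$ to $\Gamma_{i+1}$ \emph{step $i$}. The types determine the scales.

The points that reach a given disk of generation $j$ have volume at most $C\rho_j^k\prod_{i<j}J_{\tau_i}^{-1}$. When we multiply this by the bounds of Lemma~\ref{lem:valence}(1), the Jacobians and the scales cancel. Hence the points with prescribed types $\tau_0,\dots,\tau_{j-1}$ have volume at most
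\begin{equation}\label{eq:types}
C^j\exp\big(-cL\,\#\{i<j:\ \tau_i\text{ is exceptional}\}\big).
\end{equation}
Summing over the types, we get for large $L$
\begin{equation}\label{eq:rare}
\Leb_{\Gamma_0}\{x:\ \text{more than $\epsilon j$ of the first $j$ steps are exceptional}\}\le(CL^2e^{-c\epsilon L})^j\le2^{-j}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:local}}

By Fubini's theorem it suffices to prove both statements on the cores of flat disks $\Gamma_0$, with uniform constants.

\paragraph{Choice of parameters.} Take an invariant set $Z$ of measure $\beta>0$ on which $b\le0$ and $a>2\chi$, for some $\chi>0$. For item~2, let $Z$ consist of generic points of $\hnu^+$. For item~1, choose $Z$ so that, for some constants $h_0<h_1$,
\[
h(\mu_x)<h_0<h_1<\lim_{n\to\infty}\frac1n\log J_n(\hx)\qquad\text{on }Z.
\]
Fix $0<\delta<\beta/4$. For item~1, require also that $30kR\delta<(h_1-h_0)\beta$. Then take $\epsilon<\chi/10$ with
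\[
\epsilon+(12+4R')\epsilon/\chi<\delta.
\]
If $r=\infty$, now replace it by a finite $r\ge2$ with $2R/(r-1)<\epsilon/2$. This does not affect $R'$.

Consider the open sets $Y_0=\{\xi>-\epsilon L\}$ and $Y_1=\{\xi>\chi L\}$. For any set $Y$, put $Y^*=\bigcap_{0\le i<L}\hf^{-i}(Y)$. The hypotheses give $a-(b-a)^+/(r-1)\ge-\epsilon/2$ almost everywhere, and this quantity equals $a$ on $Z$. By \eqref{eq:osel}, for large $L$,
\begin{equation}\label{eq:Y}
\hmu(Y_0^*)>1-\epsilon,\qquad\hmu(Z\setminus Y_1^*)<\delta\beta/8.
\end{equation}
Write $j=\lfloor n/L\rfloor$. If $\hf^i\hx\in Y^*$, then $\hg^{\lceil i/L\rceil}\hx\in Y$. So, whenever $Y$ is open and $\hmu(Y^*)>\gamma$, we can shrink $\hU$ so that for large $n$
\begin{equation}\label{eq:freq}
\delta_{\hx}^{(n)}\in\hU\quad\Longrightarrow\quad\#\{i<j:\ \hg^i\hx\in Y\}>\gamma j.
\end{equation}
Apply this to $Y_0$. Call $x$ \emph{$n$-regular} if $\delta_{\hx}^{(n)}\in\hU$ and at most $\epsilon j$ of its first $j$ steps are exceptional. By \eqref{eq:rare}, only such points need to be considered.

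For an $n$-regular point, the decreases of $\log\rho_i$ during the first $j$ steps add up to at most $(6+2R')\epsilon Lj$. The same bound holds for the increases, because the initial scale is the largest one. A non-exceptional step with $\hg^i\hx\in Y_1$ and $\rho_{i+1}<\rho_0$ increases $\log\rho_i$ by at least $\chi L/2$. Therefore
\begin{equation}\label{eq:full}
\#\{i<j:\ \hg^i\hx\in Y_1,\ \rho_{i+1}<\rho_0\}\le\delta j.
\end{equation}

\begin{proof}[Proof of item 1]
Let $p>2/\delta$ be a large integer, chosen after $L$ and $\rho_0$. By the Shannon--McMillan--Breiman theorem, at most $e^{h_0pL}$ open Bowen balls of length $pL$ and radius $\rho_0H^{-2}$ cover the base points of $Z$, up to a set whose measure tends to zero as $p\to\infty$. Let $O$ be the open set of those $\hx$ for which:
\begin{itemize}
\item $x$ belongs to one of these balls;
\item $J_{pL}(\hx)>e^{h_1pL}$;
\item $\hg^i\hx\in Y_1$ for all but at most $\delta p$ of the indices $0\le i<p$.
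\end{itemize}
By \eqref{eq:Y} and Markov's inequality, outside a set of measure $\beta/4$ the points of $Z$ have at most $\delta pL/2$ of their first $pL$ iterates outside $Y_1^*$. The first $L$ iterates of such a point all satisfy the third condition. So $\hmu(O^*)>\beta/2$ for large $p$, and we apply \eqref{eq:freq} to $O$.

For an $n$-regular point, choose greedily disjoint intervals $[i,i+p)\subset[0,j)$ with $\hg^i\hx\in O$. If $n$ is large, their total length $j'$ is at least $\beta j/3$. By \eqref{eq:full} and the third condition, at most $2\delta j$ steps in these intervals have $\rho_{i+1}<\rho_0$. There are at most $\delta j$ intervals. So all but $5\delta j$ of their steps have $\rho_i=\rho_{i+1}=\rho_0$.

Prescribe the types, the intervals, and a Bowen ball for each interval. At each of the steps just described, Lemma~\ref{lem:valence}(2) replaces the bound $CJ_{\tau_i}$ on the number of children by $C$. Since $J_L\le H^k$, the bound \eqref{eq:types} becomes
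\[
C^j\exp(-h_1Lj'+5\delta kRLj).
\]
There are at most $(CL^2)^j$ choices of types and intervals, and then at most $e^{h_0Lj'}$ choices of balls. Hence the $n$-regular points have volume at most
\[
\big(CL^2e^{-(h_1-h_0)\beta L/6}\big)^j.
\]
This decays exponentially if $L$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of item 2]
Fix a small $\theta>0$. For $\nu$-almost every $y$, there is a Pesin block whose intersection with $\cB(\nu)$ has positive volume in every neighborhood of $y$ in its unstable manifold. Standard disks of scale $\rho_0$ have uniformly H\"older tangent planes. Sliding along stable manifolds, we find a neighborhood of $(y,E^+_y)$ and a number $v>0$ with the following property. If $z$ is in the core of a standard disk of scale $\rho_0$ and $\hat z$ is in this neighborhood, then the intrinsic ball of radius $\theta\rho_0$ about $z$ meets $\cB(\nu)$ in volume at least $v$.

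Let $W$ be a finite union of such neighborhoods, with $\hnu^+(W)$ so close to one that $\hmu\big((Y_1\cap\hg^{-1}W)^*\big)>\beta/2$. Apply \eqref{eq:freq} to $Y_1\cap\hg^{-1}W$. Call $i$ a \emph{good time} for $x$ if $\rho_i=\rho_0$ and $\hg^i\hx\in W$. By \eqref{eq:rare}, \eqref{eq:full} and the Borel--Cantelli lemma, almost every point with $\delta^{(n)}_{\hx}\in\hU$ infinitely often has infinitely many good times.

For a good time $i$, let $V_i(x)\subset\Gamma_0$ be the preimage under $g^i$ of the intrinsic ball of radius $\theta\rho_0$ about $g^i(x)$. Let $V_i^+(x)=g^{-i}(\Gamma_i)$. On standard disks, $\log J_L$ is uniformly H\"older in the parameter. By Lemma~\ref{lem:step}(1), $g^i$ therefore has bounded distortion on $V^+_i(x)$, and these sets shrink to $x$. So there is $K$, independent of $x$ and $i$, with
\[
\Leb V_i^+(x)\le K\Leb\big(V_i(x)\cap\cB(\nu)\big).
\]
If $i'\ge i$ is a good time for $x'$, the same contraction shows that $g^i(V_{i'}(x'))$ has intrinsic diameter at most $C\theta\rho_0$. As $\theta$ is small, $V_{i'}(x')\cap V_i(x)\ne\emptyset$ implies $x'\in V_i^+(x)$.

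Let $S$ be the set of points outside $\cB(\nu)$ with infinitely many good times, and let $U\supset S$ be open in $\Gamma_0$. Among the sets $V_i(x)\subset U$ with $x\in S$, choose a maximal disjoint family, proceeding by increasing $i$. The corresponding sets $V_i^+(x)$ cover $S$. So $S$ has outer measure at most $K\Leb(U\cap\cB(\nu))$, which can be made arbitrarily small.
\end{proof}

\section{Existence and finiteness of SRB measures}\label{sec:finite}

Call a probability $\mu$ on $M$ \emph{unlikely} if it has a neighborhood $\mathcal U$ such that $\vol\{x:\delta_x^{(n)}\in\mathcal U\}$ decays exponentially. Call it \emph{absorbed} if it has a neighborhood $\mathcal U$ such that almost every $x$ with $\delta_x^{(n)}\in\mathcal U$ infinitely often lies in the basin of one fixed ergodic hyperbolic SRB measure. Proposition~\ref{prop:LD}, applied to $\cX=\{E^u\}$, shows that every probability which is not $u$-Gibbs is unlikely.

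\begin{proposition}\label{prop:local}
Let $\mu$ be a $u$-Gibbs measure and $\cX$ an admissible bundle of $k$-planes. Suppose that every lift of $\mu$ in $\Gibbs$ has $a\ge0$ and $b\le ra$ almost everywhere, and has $a>0$ over the points of index $k$.
\begin{enumerate}
\item If the non-SRB components of index $k$ have positive weight in $\mu$, then $\mu$ is unlikely.
\item If the hyperbolic SRB components of index $k$ have positive weight in $\mu$, then $\mu$ is absorbed.
\end{enumerate}
\end{proposition}

\begin{proof}
In the second case, by countability, one such component $\nu$ has positive weight. In both cases the corresponding item of Theorem~\ref{thm:local} applies to every lift of $\mu$ in $\Gibbs$. These lifts form a compact set. Cover it by finitely many of the resulting open neighborhoods $\hU_i$.

By compactness, there are neighborhoods $\mathcal U$ of $\mu$ and $\mathcal V$ of $\Gibbs$ such that every element of $\mathcal V$ that projects into $\mathcal U$ belongs to some $\hU_i$. Take a compact set $\Omega$ of planes in general position that fills at least half of every fiber. If $\delta_x^{(n)}\in\mathcal U$, then for every $\hx\in\Omega$ over $x$, the measure $\delta^{(n)}_{\hx}$ is outside $\mathcal V$ or inside some $\hU_i$. Now apply Proposition~\ref{prop:LD} and Theorem~\ref{thm:local}, and in the second case the Borel--Cantelli lemma.
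\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\mu$ be a $u$-Gibbs measure, and let $k$ be the least index with positive weight in its ergodic decomposition. Let $\cX$ be given by Definition~\ref{def:rEA}. If $\hmu\in\Gibbs$ lifts $\mu$, its ergodic components are in $\Gibbs$ and project to measures of index at least $k$. So Proposition~\ref{prop:local} applies, and we obtain:
\begin{quote}
$(\dagger)$ a probability that is neither unlikely nor absorbed is $u$-Gibbs, and almost all its components of least index are non-hyperbolic SRB measures.
\end{quote}
The unlikely and the absorbed measures are covered by countably many of the neighborhoods in their definitions. So, for almost every $x$ outside the basins of the ergodic hyperbolic SRB measures, no accumulation point of $\delta_x^{(n)}$ is unlikely or absorbed. This proves item~1.

Under the hypothesis of item~2, every probability on $M$ is unlikely or absorbed. By compactness, finitely many of the neighborhoods cover the space of probabilities. Thus finitely many basins cover almost every point. Every ergodic SRB measure is physical, so it is one of these measures.
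\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:EA}, Theorem~\ref{thm:B} applies and gives item~2. For item~1, let $\mu$ be neither unlikely nor absorbed. Its components have index $\dim E^u+1$ or $\dim E^u+2$. By $(\dagger)$, those of the first kind are SRB and have $\lambda^{-c}=0$. In particular $\lambda^{-c}\ge0$ almost everywhere.

Proposition~\ref{prop:local} now applies to $\cX=\{E^c\oplus E^u\}$, for which $b<0\le a$. The components of the second kind are hyperbolic, so the two items of the proposition together show that they have weight zero. Thus $\mu$ is SRB with $\lambda^{-c}=0$ almost everywhere, and we conclude as before.
\end{proof}

\section{Exponential mixing of the SRB measures}\label{sec:mixing}

For an ergodic measure $\nu$, let $\mathcal P(\nu)\le0$ be its entropy minus the sum of its positive exponents. We use two results of Buzzi--Crovisier--Sarig, both recalled in \cite[Sections 6 and 8.1]{COSY}.

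\begin{enumerate}
\item[(i)] \cite[Proposition 2.21]{BCS}. Let $P_N$ be the set of points with a splitting $T_xM=E\oplus F$ such that $\|Df^{iN}|_E\|$ and $\|Df^{-iN}|_F\|$ are at most $e^{-\chi iN}$ for all $i\ge0$. For every $\varepsilon>0$ there is a $(\chi,\varepsilon)$-Pesin block $\Lambda$ with $\nu(M\setminus\Lambda)\le K\nu(M\setminus P_N)$ for all invariant $\nu$. The constant $K$ does not depend on $N$.
\item[(ii)] \cite[Theorem G]{BCS}. Let $\mu$ be an ergodic hyperbolic SRB measure. Suppose that for some $\chi>0$ and every $\varepsilon>0$, a single $(\chi,\varepsilon)$-Pesin block has measure at least $1/2$ for all ergodic $\nu$ on the Borel homoclinic class of $\mu$ with $\mathcal P(\nu)$ close enough to $0$. Then $\mu$ satisfies the conclusions of Theorem~\ref{thm:C}.
\end{enumerate}

Assume the hypotheses of Theorem~\ref{thm:C}. Let $k$ be the common index, and let $\mu_1,\dots,\mu_p$ be the ergodic SRB measures. The ergodic measures on their homoclinic classes are hyperbolic of index $k$.

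\begin{lemma}\label{lem:pressure}
Let $\nu_n$ be ergodic hyperbolic measures of index $k$, with $\mathcal P(\nu_n)\to0$ and $\nu_n\to\mu$. Then $\mu$ is a convex combination of $\mu_1,\dots,\mu_p$, and $\hnu_n^\pm\to\hmu^\pm$.
\end{lemma}

\begin{proof}
Let $\hmu$ be an accumulation point of $\hnu_n^+$, and suppose that it is not a convex combination of the $\hmu_i^+$. If $\hmu\notin\Gibbs$, apply Proposition~\ref{prop:LD}. Otherwise $\hmu=\hmu^+$ and $\mu$ is not SRB, and we apply Theorem~\ref{thm:local}. In both cases we get an open set $\hU\ni\hmu$ and $c>0$ such that
\begin{equation}\label{eq:upper}
\hvol\{\hx\in\Omega:\ \delta^{(n)}_{\hx}\in\hU\}\le C_\Omega\, e^{-cn}
\end{equation}
for every compact set $\Omega$ of planes in general position.

We compare this with a lower bound in the spirit of Young \cite{Young}. Take $\nu$ in the sequence with positive entropy, $\hnu^+\in\hU$ and $\mathcal P(\nu)>-c/4$. By Katok's theorem \cite{Katok}, in the form given in \cite{ACW}, there are horseshoes whose entropy is almost $h(\nu)$, and whose invariant measures are all close to $\nu$ and have almost the same exponents. Since $\hnu^+$ is the only lift of $\nu$ that maximizes $\int\log J_1$, we can choose one for which the lifts of all these measures to $E^+$ lie in $\hU$.

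By the volume lemma \cite{BR}, the points that stay in a small isolating neighborhood of the horseshoe for $n$ iterates have volume at least $e^{-cn/2}$ for large $n$. Every plane in the unstable cone at such a point has $\delta^{(n)}_{\hx}\in\hU$ for large $n$. This contradicts \eqref{eq:upper} when $\Omega$ fills nearly all of every fiber.

Thus $\mu$ is a convex combination of the $\mu_i$ and $\hnu_n^+\to\hmu^+$. The sums of the positive exponents converge, and so do the integrals of $\log|\det Df|$. Hence the sums of the negative exponents converge. The minimizing property of $\hmu^-$ gives $\hnu_n^-\to\hmu^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $\chi>0$ such that all exponents of the $\mu_i$ have modulus greater than $3\chi$. Given $\delta>0$, choose $N$ such that
\[
K_N=\big\{\|Df^N|_{E^-}\|<e^{-2\chi N},\ \|Df^{-N}|_{E^+}\|<e^{-2\chi N}\big\}
\]
has measure greater than $1-\delta$ for every $\mu_i$. Each inequality defines an open set of planes. By Lemma~\ref{lem:pressure}, $\nu(K_N)>1-2\delta$ for every ergodic hyperbolic $\nu$ of index $k$ with $\mathcal P(\nu)$ close to $0$.

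A point belongs to $P_N$ if every initial segment of its orbits under $f^N$ and $f^{-N}$ spends a proportion at most $\chi/(R+2\chi)$ of its time outside $K_N$. The maximal ergodic inequality gives $\nu(M\setminus P_N)\le4\delta(R+2\chi)/\chi$. For each $\varepsilon$, choose $\delta$ small and apply (i) and (ii).
\end{proof}

\section{Examples of expanding on average systems}\label{sec:examples}

\subsection{Skew products over a fast base}\label{sec:skew}

Fix a symmetric matrix $A\in SL(2,\mathbb Z)$, with eigenvalues $\lambda>1>\lambda^{-1}$, which has at least four fixed points $q_0=0,q_1,q_2,q_3$ in $\T^2$. Given a $C^r$ loop $(G_t)_{t\in\R/\mathbb Z}$ of diffeomorphisms of a torus, put
\[
f(\omega,z)=(A^m\omega,\ G_{\omega_1}(z)),\qquad\omega=(\omega_1,\omega_2)\in\T^2.
\]
Suppose that the derivatives $DG_t$ send a closed cone $\mathcal C$, around a two-dimensional plane $\E$, strictly into itself. The fiber direction then has a dominated splitting $E'\oplus E^c$ with $E^c\subset\mathcal C$. We suppose that $E'$ is contracted. For large $m$, $f$ is partially hyperbolic and $u$-center bunched, with center $E^c$.

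Cut the unstable leaves at $\omega_1=0$ into \emph{plaques}, parametrized by $t=\omega_1\in[0,1)$. The conditional measures of $u$-Gibbs measures on plaques, and on lifted plaques, equal $dt$. Let $f^n_\omega$ be the fiber maps of $f^n$. The unstable holonomy between the fibers over $\omega$ and $\omega'$ is
\[
\lim_{n\to\infty}f^n_{A^{-mn}\omega'}\circ(f^n_{A^{-mn}\omega})^{-1}.
\]
Along a plaque, the $n$-th term differs from the previous one by at most $(K\lambda^{-m\min\{1,r-1\}})^n$ in the $C^1$ norm, with $K$ independent of $m$. So these holonomies tend to the identity in $C^1$ as $m\to\infty$. Their derivatives preserve $E^c$ and give $h^u$.

Consequently, in the setting of Lemma~\ref{lem:EA}, every ergodic $\hmu\in\Gibbs$ satisfies
\begin{equation}\label{eq:avg}
a(\hmu)\ge\inf_{z,\ v\in\mathcal C,\ |v|=1}\int_0^1\log|D_zG_tv|\,dt-o(1),\qquad m\to\infty.
\end{equation}
We will combine this with the following consequence of Jensen's formula:
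\begin{equation}\label{eq:jensen}
\int_0^1\log|v_1+v_2\cos2\pi t|\,dt\ge\log\max\{|v_1|,|v_2|\}-\log2.
\end{equation}

\subsection{Zero and negative exponent gap}

Let $e^u$ be a unit unstable vector of $A$, and let $N=\lambda^l$ be large. For a smooth circle diffeomorphism $h$ with $h'\ge1/2$, define on $\T^2\times\T^1$
\[
G_t(x,y)=\Big(A^l\big(x+\tfrac1{2\pi}\sin2\pi(y+t)\,e^u\big),\ h(y+t)-t\Big).
\]
The center is spanned by $e^u$ and $\partial_y$, and the center derivative is
\[
\begin{pmatrix}N&N\cos2\pi(y+t)\\0&h'(y+t)\end{pmatrix}.
\]
By \eqref{eq:avg}, \eqref{eq:jensen} and Lemma~\ref{lem:EA}, $f$ is expanding on average. The center exponents of any ergodic $u$-Gibbs measure are $\log N$ and $\int_0^1\log h'\,dt+o(1)$.

If $h$ is the identity, then $C_{EA}=\log N$ and $\Gap=0$. The coordinate $y$ is a first integral, so there is no physical measure.

Suppose instead that $h(0)=0$ and $h'(0)=N$. Then $\int_0^1\log h'\,dt<0$, so every ergodic $u$-Gibbs measure has $\lambda^{-c}<0$, and Theorems~\ref{thm:A}--\ref{thm:C} apply. At the fixed point $0$, the center derivative has the double eigenvalue $N$. Hence $E^c$ has no dominated splitting, and $\Gap\le-\log N$.

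\subsection{An example without SRB measures}

Fix $1<r<r'<\infty$. The fiber is $\T^2\times\T^2$. We start from $\cL=A^l\times A^{l'}$, where $l'/l$ is a fixed rational number in $(r,r')$ and $l$ is large. The unstable eigenvalues are $N=\lambda^l$ and $B=\lambda^{l'}>N^r$. Let $(x,\bar x)$ and $(y,\bar y)$ be local unstable and stable coordinates on the two factors. We write $z=(x,y,\bar x,\bar y)$, call $y$ the \emph{height}, and let $\E$ be the $(x,y)$-plane.

The origin will become a saddle for the center dynamics. An interval of its unstable axis will be bent into a staircase, which can be made $C^r$ because $B>N^r$. The stairs follow different itineraries and all return very close to the stable manifold of the saddle, where the process starts again. We will see that the unstable manifolds of an SRB measure could not avoid this trap.

After $l$, the parameters below are chosen in the order $\eta$, $\rho_1$, $n_0$, the loop $c$, and $m$.

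\paragraph{Itineraries.} Let $R_i=\{|y|,|\bar y|\le\rho\}$ be the square centered at $q_i$. Take $\rho$ so small that the $4\rho$-neighborhoods of these squares are disjoint embedded disks. There is $C_0$ such that every unstable segment of length $C_0$ fully crosses each $R_j$ inside $\{|\bar y|<\rho/4\}$.

So there are intervals $U_{ij}\subset[-C_0/B,C_0/B]$ such that $A^{l'}$ maps $R_i\cap\{y\in U_{ij}\}$ into $R_j\cap\{|\bar y|<\rho/2\}$, and maps the heights in $U_{ij}$ affinely onto $[-\rho,\rho]$. We take $U_{11}$ centered at $0$. The heights that follow a word $w=w_0\dots w_n$ through these intervals form an interval $U_w$ of length $2\rho B^{-n}$. Its midpoint $y_w$ ends at height $0$.

After following the word $1^n0$, a point has $\bar y=\bar y_*+O(B^{-n})$ for a fixed number $\bar y_*$. Put
\[
\zin=(0,0,0,\bar y_*),\qquad\zout=(\rho/2,0,0,0).
\]
Choose positive integers $D,T,T'$, in this order, such that
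\begin{equation}\label{eq:DTT}
2^D\ge6N,\qquad N^T>B^{r(D+1)},\qquad B^{T'}>\big(3N^{T'+T+D+2}\big)^r.
\end{equation}
The last choice is possible because $B>N^r$. For $v\in\{1,2\}^{Dn}$, consider the word
\[
w(v)=0\,1^{T'n}\,3\,1^n\,2\,v\,1^{Tn}\,0.
\]
It has $t_n=(T'+T+D+1)n+3$ transitions, of which $t'_n\ge Tn$ come after the letter $3$. Let $\varepsilon=B^{-3(T'+T+D+2)}$.

\paragraph{The saddle.} Take smooth monotone functions $\alpha,\beta$ on $[0,1]$. On the first half of the interval, $\alpha$ goes from $0$ to $1$ and $\beta=B$. On the second half, $\alpha=1$ and $\beta$ goes from $B$ to $\varepsilon$. For $|\theta|\le1$ put
\[
\cL_{s,\theta}=\begin{pmatrix}N&N\alpha(s)\theta\\0&\beta(s)\end{pmatrix}\oplus\frac{\beta(s)}B\begin{pmatrix}N^{-1}&0\\0&B^{-1}\end{pmatrix}.
\]
Then $\cL_{0,\theta}=\cL$, and the first block always dominates the second.

For small $\eta>0$, take a smooth function $s(z)\in[0,1]$ which equals $1$ near the origin, vanishes for $|z|\ge\eta\rho$, and satisfies $|z|\,|\nabla s|\le\eta$. A slowly varying function of $\log|z|$ will do. Define $g_\theta(z)=\cL_{s(z),\theta}\,z$ near the origin, and $g_\theta=\cL$ elsewhere. Then $Dg_\theta=\cL_{s(z),\theta}+O(\eta)$. So $g_\theta$ is a local diffeomorphism homotopic to $\cL$, hence a diffeomorphism.

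The forward orbit of $\zin$ and the backward orbit of $\zout$ converge to $0$ and do not depend on $\theta$. Only finitely many of their points lie outside the interior of $\{s=1\}$. We modify $s$ to be constant near each of them, keeping its value there and at most tripling the gradient bound. Thus $g_\theta$ is linear near the origin and near every point of both orbits. Let $\mathcal W$ be the open cube of small radius $\rho_1$ about $\zin$.

\paragraph{Three perturbations.} For $n\ge n_0$ put
\[
I_n=\rho/2+[3^{-n},2\cdot3^{-n}],\qquad I'_n=N^{-n}I_n,\qquad d_n=N^{-t_n}|I'_{n+1}|.
\]
We define three vector fields with values in $\E$.

\emph{The shifts.} Take $C_1$ such that every unstable segment of length $C_1$ fully crosses the rectangle $\{|x|\le\rho,\ |\bar x|\le\rho_1/2\}$. Choose numbers $c_v$, for $v\in\{1,2\}^{Dn}$, such that the points $N^{t'_n}c_v$ are equally spaced in $[0,C_1]$. The intervals $U_{31^n2v}$ are pairwise disjoint. Let $\Phi$ be a sum of bump functions supported in them, with $\Phi=c_v$ on the middle half of $U_{31^n2v}$. The bumps of order $n$ have $C^r$ norm $O(N^{-Tn}B^{r(D+1)n})$. The first field is $\Phi(y)\partial_x$ on $\T^2\times R_3$, cut off in the region $|\bar y|>\rho/2$.

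\emph{The staircases.} Divide $I_n$ into intervals of length $(1+8n^{-2})d_n$, leaving a shorter remainder. The concentric intervals of length $(1+4n^{-2})d_n$ are the \emph{stairs}. To the stair with midpoint $x$, assign a label $v$ such that the point
\[
A^{lt_n}(x,0)+N^{t'_n}c_v\,\partial_x
\]
lies in the rectangle above, with first coordinate within $n^{-2}|I'_{n+1}|$ of the midpoint of $I'_{n+1}$. This is possible for large $n$ because $2^D\ge6N$.

Let $\Psi$ be a sum of bump functions supported in the intervals of the subdivision, with $\Psi=y_{w(v)}-y_{01}$ on each stair labelled $v$. Since $|y_{w(v)}-y_{01}|\le B^{-T'n}$, the bumps of order $n$ have $C^r$ norm $O\big(B^{-T'n}(n^{-2}d_n)^{-r}\big)$. The second field is $(y_{01}+\Psi(x))\partial_y$ on the ball of radius $\rho/8$ about $\zout$, cut off inside the ball of radius $\rho/4$.

\emph{The noise.} Let
\[
\mathcal Q=(R_0\times R_0)\cup\big(\T^2\times(R_1\cup R_2\cup R_3)\big).
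\]
Let $\zeta$ be a smooth function that vanishes on $\mathcal Q$ and equals $1$ outside its $\rho$-neighborhood. The third field is $\zeta(z)\cL^{-1}c(t)$, where $c$ is a smooth loop that is very dense in $[0,C_0]^2\subset\E$.

By \eqref{eq:DTT}, the norms of the bumps decay exponentially. So $\Phi$ and $\Psi$ are $C^r$, with small norm when $n_0$ is large. The cut-off functions do not depend on $l$. Hence the sum $p_t$ of the three fields satisfies $\|D_zp_t\|\le1/10$. We set
\[
G_t=g_{\cos2\pi t}\circ(\mathrm{id}+p_t).
\]

\begin{lemma}\label{lem:secant}
Let $\mathcal C$ be the cone of width $\sqrt\eta$ around $\E$, and lift $G_t$ to $\R^4$. If $0\ne z-z'\in\mathcal C$, then $G_tz-G_tz'$ lies in the cone of half this width, and
\begin{equation}\label{eq:secant}
\int_0^1\log\frac{|G_tz-G_tz'|}{|z-z'|}\,dt\ge\log N-2.
\end{equation}
For large $m$, the map $f$ is partially hyperbolic, $u$-center bunched and expanding on average, and it satisfies $(\ast_{r'})$.
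\end{lemma}

\begin{proof}
Let $u=z-z'$. Suppose first that both points are within $\rho/4$ of the same lattice point, say $0$, with $|z'|\le|z|$. There $p_t=0$, and $|s(z)-s(z')|\,|z'|=O(\eta|u|)$. Hence
\[
G_tz-G_tz'=\cL_{s(z),\cos2\pi t}\,u+O(\eta|u|).
\]
Otherwise, either $|u|\ge\rho/8$ or neither point meets the support of $s$. In both cases
\[
G_tz-G_tz'=\cL\big(u+p_t(z)-p_t(z')\big)+O(\eta|u|).
\]
For small $\eta$, these formulas give the invariance of the cone. If $\alpha=1$ in the first formula, \eqref{eq:secant} follows from \eqref{eq:jensen}. In all other cases $u$ is expanded by at least $N/2$.

Letting $z'\to z$ gives the same estimates for tangent vectors. It also shows that the fiber derivative has norm at most $2/N$ modulo $E^c$, and Jacobian at most $2NB$ on $E^c$. So Subsection~\ref{sec:skew} applies. By \eqref{eq:avg}, every ergodic $\hmu\in\Gibbs$ has $a(\hmu)\ge\log N-3$, and hence $b(\hmu)\le\log B+4$. For large $l$ this gives $a>0$ and $b<r'a$. We conclude by Lemma~\ref{lem:EA}.
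\end{proof}

Let $\alpha_i,\beta_i$ be the values of $\alpha\circ s$ and $\beta\circ s$ along the forward orbit of $\zin$. Define the continuous function
\[
\Theta(\omega)=\sum_{i\ge0}N^{-i}\alpha_i\,\beta_0\cdots\beta_{i-1}\cos2\pi(A^{mi}\omega)_1.
\]

\begin{lemma}\label{lem:trap}
For $n\ge n_0$ there are sets $K_n\subset I'_n$ of positive length, and functions $\Theta_n$ converging to $\Theta$, with the following property. If $z\in\mathcal W$ and $x+\Theta_n(\omega)y\in K_n$, then $(\omega,z)$ is not in the basin of any ergodic SRB measure.
\end{lemma}

\begin{proof}
Consider first a point of $\mathcal W$ with $y=0$ and $x\in I'_n$. It follows the forward orbit of $\zin$, stays near the origin, and leaves along the backward orbit of $\zout$. After $n$ iterates it has height $0$, first coordinate in $I_n$, and exponentially small stable coordinates.

Suppose that it now lies over a stair with label $v$. It is lifted to the height $y_{w(v)}$ and follows $w(v)$. It is shifted by $c_v$ at the letter $3$, and it returns to $\mathcal W\cap\{y=0\}$ after $t_n$ iterates. We call these $n+t_n$ iterates \emph{round $n$}. The orbit stays in $\mathcal Q$, so the noise does not act on it.

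Each stair contains an interval of length $d_n$, at distance at least $n^{-2}d_n$ from its ends, that is mapped affinely onto $I'_{n+1}$. These intervals fill a proportion $1-O(n^{-2})$ of $I_n$. Hence the set $K_n$ of those $x\in I'_n$ that complete all the rounds $n,n+1,\dots$ has positive length. It does not depend on $\omega$, $\bar x$ or $\bar y$.

The rounds become longer and longer, and each contains the letter $3$ only once. So the limits of the empirical measures of these points are carried by $\T^2\times\{0\}$ and $\T^4\times\Lambda$, where $\Lambda$ is the horseshoe of itineraries in $\{1,2\}$. The entropy relative to the base is $0$ on the first set, and at most $\log N+\log2$ on the second. The positive center exponents add up to $\log N$ and to $\log N+\log B$, respectively. Thus neither set carries an SRB measure.

It remains to treat $y\ne0$. Along all the orbits above, the derivative on $\E$ during round $n$ is the same map
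\[
(x,y)\mapsto\big(N^{n+t_n}(x+\Theta'_n(\omega)y),\ e_ny\big),
\]
where $\Theta'_n=\Theta+O(\varepsilon^nN^{-n})$ and $e_n=O(\varepsilon^nB^{t_n})$. Let $(\Theta_n)$ be the bounded solution of
\[
\Theta_n(\omega)=\Theta'_n(\omega)+N^{-n-t_n}e_n\,\Theta_{n+1}\big(A^{m(n+t_n)}\omega\big).
\]
Round $n$ sends the vector $(-\Theta_ny,y)$ to $(-\Theta_{n+1}e_ny,\,e_ny)$. Let $|y|\le\rho_1$. At time $i\le n$ the image of this vector has size $O(\rho_1\varepsilon^i+\varepsilon^nB^{t_n})$. During the rest of the round it has size $O(\varepsilon^nB^{t_n})$.

By the choice of $\varepsilon$, the last quantity is negligible compared with $n^{-2}d_n$ and with $|U_{31^n2v}|$. So, for small $\rho_1$ and large $n_0$, the point displaced by this vector remains in the same regions where the fiber maps are affine. It is therefore forward asymptotic to the original point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
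By Lemma~\ref{lem:secant}, it remains to exclude an ergodic SRB measure $\mu$. By Lemma~\ref{lem:EA}, it would have $\lambda^{+c}>0$. For a typical point $(\omega,z)$, let $W(\omega,z)$ be its Pesin unstable manifold inside the fiber. This is a connected immersed manifold of dimension one or two, tangent to $E^c$. Along a plaque, these manifolds correspond under the holonomies. Since $\mu$ is SRB and the holonomies are $C^1$, almost every point of a typical $W$ is in $\cB(\mu)$. The secants of a lift of $W$ to $\R^4$ lie in $\mathcal C$, because they are forward images of very short secants of local unstable manifolds.

\emph{Step 1: the lifts of $W$ are unbounded.} Let $\Delta$ be their diameter, and suppose that it is finite almost everywhere. Then $\log\Delta\circ f-\log\Delta$ is bounded, so its integral vanishes. On each plaque, choose a pair of points that almost realizes $\Delta$ in one fiber, and transport it by the holonomies. These are $C^1$-close to the identity. By \eqref{eq:secant}, the average of $\log\Delta\circ f-\log\Delta$ on the plaque is at least $\log N-3>0$, a contradiction. By ergodicity, $\Delta=\infty$ almost everywhere.

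\emph{Step 2: with positive probability, $W$ leaves the $2\rho$-neighborhood of $\mathcal Q$.} Suppose not. By Step~1, almost every $W$ lies in the $2\rho$-neighborhood of $\T^2\times R_i$ for some $i\ne0$. There the maps $G_t$ preserve and uniformly expand the planes parallel to $\E$. So $W$ is open in such a plane, and its forward images contain arbitrarily large disks. These do not fit in the neighborhood.

\emph{Step 3: $W$ falls into the trap.} Fix $T_0$ such that $N^{T_0}C_0\ge C_1$ and $B^{-T_0}$ is much smaller than $\rho_1$. Then fix a small $\delta_0>0$. Neither depends on $c$ or $m$. By Steps~1 and~2, on a set of plaques of positive measure, $W$ contains an arc in $\{\zeta=1\}$, away from its boundary, whose endpoints are $\delta_0$ apart and whose diameter is at most $2\delta_0$. Near this arc, $G_t=\cL+c(t)$.

Let $z_0$ be the midpoint of the two endpoints. There is $c_*\in[0,C_0]^2$ such that $\cL z_0+c_*$ follows the word $1^{T_0}0$ and arrives at a point with $x=y=0$ in the middle half of $\mathcal W$. Suppose that $c(t)$ is close to $c_*$ and $m$ is large. After $T_0+1$ iterates, the arc over the point $t$ of the plaque lies in $\mathcal W$. The $\E$-components of its endpoints are as close as we like to $\pm(u_1,u_2)$, for a vector with $|(u_1,u_2)|\ge\delta_0$.

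Changing $t$ by $O(\lambda^{-m})$, we can arrange that all the later values of $\cos2\pi\omega_1$ have modulus at least $1/2$ and a common sign of our choice. The coefficients in the series for $\Theta$ are nonnegative and not all zero. So we can arrange that, at the arrival time, $\Theta u_1u_2\ge0$ and $|\Theta|$ is bounded below independently of $c$ and $m$. Then $|u_1+\Theta u_2|$ is bounded below too. If the loop $c$ is dense enough and $m$ is large, $x+\Theta y$ takes opposite signs at the two endpoints.

This is an open condition on $t$. So it holds for some $t$ for which almost every point of the image manifold $W'$ is in $\cB(\mu)$. For large $n$, the values of $x+\Theta_ny$ on $W'\cap\mathcal W$ cover $I'_n$. The preimage of $K_n$ then has positive volume in $W'$. Indeed, the function is Lipschitz if $\dim W'=1$, and it is a submersion if $\dim W'=2$. This contradicts Lemma~\ref{lem:trap}.
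\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ABV} J. F. Alves, C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, \emph{Invent. Math.} 140 (2000).

\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, $C^1$ density of stable ergodicity, \emph{Adv. Math.} 379 (2021).

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BB} S. Ben Ovadia and D. Burguet, Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms, arXiv:2506.18238.

\bibitem{BDV} C. Bonatti, L. D\'iaz and M. Viana, \emph{Dynamics Beyond Uniform Hyperbolicity}, Springer, 2005.

\bibitem{BV} C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly contracting, \emph{Israel J. Math.} 115 (2000).

\bibitem{BR} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975).

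\bibitem{Brown} A. Brown, Smoothness of stable holonomies inside center-stable manifolds, \emph{Ergodic Theory Dynam. Systems} 42 (2022).

\bibitem{BG} Yu. Brudnyi and M. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR Izv.} 7 (1973).

\bibitem{BurguetPhysical} D. Burguet, Entropy of physical measures for $C^\infty$ dynamical systems, \emph{Comm. Math. Phys.} 375 (2020).

\bibitem{BurguetSurface} D. Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, \emph{Invent. Math.} 235 (2024).

\bibitem{BurguetCenter} D. Burguet, SRB measures for partially hyperbolic systems with one-dimensional center subbundles, arXiv:2403.11654.

\bibitem{Buzzi} J. Buzzi, $C^r$ surface diffeomorphisms with no maximal entropy measure, \emph{Ergodic Theory Dynam. Systems} 34 (2014).

\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv:2501.07455.

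\bibitem{CaoMi} Y. Cao and Z. Mi, Physical measures for partially hyperbolic systems with $u$-definite subbundles, arXiv:2610.24743.

\bibitem{COSY} P. D. Carrasco, D. Obata, R. Saghin and J. Yang, Expanding on average diffeomorphisms, arXiv:2610.25559.

\bibitem{CDP} V. Climenhaga, D. Dolgopyat and Ya. Pesin, Non-stationary non-uniform hyperbolicity: SRB measures for dissipative maps, \emph{Comm. Math. Phys.} 346 (2016).

\bibitem{CYZ} S. Crovisier, D. Yang and J. Zhang, Empirical measures of partially hyperbolic attractors, \emph{Comm. Math. Phys.} 375 (2020).

\bibitem{Dolgopyat} D. Dolgopyat, Limit theorems for partially hyperbolic systems, \emph{Trans. Amer. Math. Soc.} 356 (2004).

\bibitem{FK} H. Furstenberg and Yu. Kifer, Random matrix products and measures on projective spaces, \emph{Israel J. Math.} 46 (1983).

\bibitem{HYY} Y. Hua, F. Yang and J. Yang, A new criterion of physical measures for partially hyperbolic diffeomorphisms, \emph{Trans. Amer. Math. Soc.} 373 (2020).

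\bibitem{Katok} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).

\bibitem{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, \emph{Ann. of Math.} 122 (1985).

\bibitem{Non} \emph{Nonexistence of physical and SRB measures}, preprint, arXiv:2612.26815.

\bibitem{Palis} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000).

\bibitem{PS} Ya. Pesin and Ya. Sinai, Gibbs measures for partially hyperbolic attractors, \emph{Ergodic Theory Dynam. Systems} 2 (1982).

\bibitem{Saghin} R. Saghin, On invariant holonomies between centers, \emph{Ergodic Theory Dynam. Systems} 45 (2025).

\bibitem{Yomdin} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).

\bibitem{Young} L.-S. Young, Large deviations in dynamical systems, \emph{Trans. Amer. Math. Soc.} 318 (1990).

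\end{thebibliography}

\end{document}
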